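\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T^d_L}
\newcommand{\E}{\mathbb E}\newcommand{\bP}{\mathbb P}\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\eps}{\varepsilon}
\newcommand{\sP}{\mathsf P}\newcommand{\sC}{\mathsf C}\newcommand{\sU}{\mathsf U}

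\title[Nucleation in the McKean--Vlasov particle system]{Critical droplets and the nucleation rate of the McKean--Vlasov particle system in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nucleation, metastability, Kac potential, McKean--Vlasov free energy, mountain pass, critical droplet.}

\begin{document}
\begin{abstract}
We consider Brownian particles on a torus of side $L$, in any dimension, with an attractive pair potential of unit range and strength $1/n$. The temperature is fixed and the density $n\rho$ lies anywhere below the spinodal. We prove that clusters form at the rate $L^d e^{-n\Delta+o(n)}$ as $n,L\to\infty$, with no relation between $n$ and $L$. In particular, the thermodynamic limit may be taken first. Here $\Delta$ is the mountain pass value of the McKean--Vlasov free energy on $\R^d$, and it is attained by a critical droplet. Starting from a restricted Gibbs ensemble in a volume $e^{n\theta}$, $\theta<\Delta$, the first cluster appears at time $e^{n(\Delta-\theta)+o(n)}$, and the system leaves the uniform phase through a critical droplet. The barrier vanishes at the spinodal if and only if $d\le5$. No assumption is made on the critical points of the free energy.
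\end{abstract}
\maketitle

\section{Introduction}
Systems of weakly interacting diffusions converge, as the number of particles grows, to a gradient flow of the McKean--Vlasov free energy. Since the work of Dawson and G\"artner \cite{DG87,DG89}, one expects the time that the particles spend near a local minimum of this energy to be set by a barrier. Gvalani and Schlichting \cite{GS20} realised such barriers as critical values, by a mountain pass theorem in the space of probability measures. For attractive potentials of short range they bounded from above the probability that the uniform state turns into a clustered one in a fixed time. They left open the matching lower bound, the behaviour over long times, and the description of the saddle. Long-time estimates have since been obtained in \cite{BM21,Mon25,CC26}, and Banerjee \cite{Ban26} has found the sharp exponential time scales on the circle when there are finitely many critical orbits. In these works the domain and the range of the potential stay fixed as the number of particles grows.

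A potential of short range poses a further problem, that of nucleation. To see what to expect, recall that a diffusion $dY=-\nabla U(Y)\,dt+\sqrt{2/n}\,dB$ leaves a well of depth $\Delta$ at the rate $e^{-n\Delta+o(n)}$. Among $L^d$ independent copies, the first escape occurs at the rate $L^de^{-n\Delta+o(n)}$. Nucleation theory \cite{CH59,Lan69} asserts that a supersaturated vapour in a volume $L^d$ behaves in the same way, with $\Delta$ the free energy of a critical droplet in the whole space. But different regions of a vapour are not independent, because they share a conserved number of particles. If $L$ is exponentially large in $n$, then subcritical droplets are always present, and the density may have no time to equilibrate across the system. Moreover, the error $o(n)$ per unit volume in a large deviations principle may exceed the barrier itself.

In this paper we prove the assertion of nucleation theory for the McKean--Vlasov particle system. Write $Q_r(x)=x+[-r,r]^d$ and $Q_r=Q_r(0)$. Throughout, $d\ge1$, $0<\rho<1$, and
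\[
K\ge0\text{ is even and Lipschitz},\qquad \operatorname{supp}K\subset Q_1,\qquad K(0)>0,\qquad \textstyle\int K=1 .
\]
Given integers $N$ and $L\ge3$, we put $n=N/(\rho L^d)$ and consider, on the torus $\T$ of side $L$,
\begin{equation}\label{sde}
dX^i_t=\frac1n\sum_{j\ne i}\nabla K(X^i_t-X^j_t)\,dt+\sqrt2\,dB^i_t,\qquad \mu_t=\frac1n\sum_{i=1}^N\delta_{X^i_t}.
\end{equation}
After rescaling space and time, this is the system of \cite{GS20} on the unit torus, at inverse temperature $\rho$, with the localised potential $-L^dK(L\,\cdot)$. The class includes the noisy Hegselmann--Krause model and the potentials of \cite{GGH+25}. The value $\rho=1$ is the spinodal, beyond which the uniform state is linearly unstable on large tori. Let $\cK(v)=\langle v,K*v\rangle$. The process \eqref{sde} has a unique weak solution, and it is reversible, with Gibbs measure and Dirichlet form
\[
\pi(dx)\propto e^{\frac n2\cK(\mu)}\,dx,\qquad \cE(f)=\int|\nabla f|^2\,d\pi .
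\]

We first describe the barrier. The free energy of a profile $\rho+v$ on $\R^d$, relative to the uniform state, is
\[
\Omega(v)=\int h(v)-\tfrac12\cK(v),\qquad h(s)=(\rho+s)\log(1+s/\rho)-s .
\]
For $s\ge0$ put $j(s)=s\log(1+s/\rho)$ and $p(s)=h(s)-\frac12j(s)$, and let $p(s)=0$ for $s<0$. Write $\cJ(v)=\int j(v)$, $\cP(v)=\int p(v)$ and $\cC=\{v\ge0:\ 0<\cJ(v)<\infty\}$, and define
\[
\Delta=\inf_{v\in\cC}\ \max_{t>0}\ \Omega(tv).
\]

\begin{thm}\label{thm:drop}
\leavevmode
\begin{enumerate}
\item We have $\Delta=\min\{\cP(v):v\in\cC,\ \cK(v)\ge\cJ(v)\}\in(0,\infty)$. Every minimiser $V$ is positive and continuous, vanishes at infinity, and satisfies $\rho+V=\rho e^{K*V}$ and $\Omega(V)=\Delta$. If $K$ is radially nonincreasing, then so is some minimiser.
\item $\Delta$ is the infimum of $\sup_t\Omega(\gamma_t)$ over continuous paths $\gamma$ in $\{v\in L^2(\R^d):v\ge-\rho\}$ from $0$ to $\{\Omega<0\}$.
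\item As $\rho\uparrow1$, we have $\Delta\asymp(1-\rho)^{3-d/2}$ if $d\le5$, and $\Delta\asymp1$ if $d\ge6$.
\end{enumerate}
\end{thm}

We call a minimiser in (a) whose maximum is at the origin a \emph{critical droplet}.

The quantity $n\|K*\mu\|_\infty$ is comparable to the largest number of particles in a unit cube. We therefore define the time of formation of a cluster of size $M$ as the exit time $\tau_M$ from
\[
D_M=\{x\in(\T)^N:\ \|K*\mu\|_\infty<M\}.
\]
The \emph{nucleation rate} is the principal Dirichlet eigenvalue
$\lambda_M=\inf\{\cE(f):f\in H^1_0(D_M),\ \|f\|_{L^2(\pi)}=1\}$.
It is the slowest exponential rate at which $\bP(\tau_M>t)$ can decay. Under the corresponding quasi-stationary law, $\tau_M$ is exactly exponential with parameter $\lambda_M$. Our main result is the following.

\begin{thm}\label{thm:rate}
There is $M_0$ such that for all $M\ge M_0$ and $\eps>0$ there are $n_0,L_0$ with
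\[
e^{-n(\Delta+\eps)}\le\frac{\lambda_M}{L^d}\le e^{-n(\Delta-\eps)}\qquad\text{whenever }n\ge n_0\text{ and }L\ge L_0 .
\]
\end{thm}

There is no upper restriction on $L$. The theorem thus determines, to exponential order, the nucleation rate per unit volume in the thermodynamic limit.

The next result follows the system from an explicit initial law. For an integer $R\ge3$, fix an even Lipschitz probability density $\eta$ supported in $Q_a$, where $a=R^{-2d-1}$. Put $u_\mu=\eta*\mu$ and
\begin{equation}\label{defS}
F_x(\mu)=\int_{Q_R(x)}p(u_\mu-\rho),\qquad \cS=\{F_x<\Delta\text{ for all }x\in\Z^d\},\qquad \nu=\pi(\,\cdot\mid\cS).
\end{equation}
By Theorem \ref{thm:drop}(a), $\cS$ consists of the configurations in which no window $Q_R(x)$ has enough excess density to hold a critical droplet. Let $\sigma$ be the exit time from $\cS$.

\begin{thm}\label{thm:time}
For every $\eps>0$ there is $R_0$ with the following property. For $R\ge R_0$ and $M\ge M_0$ there are $c,n_0,L_0>0$ such that, if $n\ge n_0$, $L\ge L_0$ and $L^d\le e^{n(\Delta-\eps)}$, then with $\bP_\nu$-probability at least $1-e^{-cn}$:
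\begin{enumerate}
\item $L^{-d}e^{n(\Delta-\eps)}\le\sigma\le\tau_M\le L^{-d}e^{n(\Delta+\eps)}$;
\item there are $y\in\T$ and a critical droplet $V$ with $\|u_{\mu_\sigma}(y+\cdot)-\rho-V\|_{L^1(Q_{1/\eps})}\le\eps$.
\end{enumerate}
The mean $\E_\nu\tau_M$ also lies between the two bounds in \textup{(a)}.
\end{thm}

In particular, suppose that $n,L\to\infty$ with $n^{-1}\log L^d\to\theta\in[0,\Delta)$, and that $R\to\infty$ slowly enough. Then $n^{-1}\log\tau_M\to\Delta-\theta$ in probability. Part (b) identifies the transition state.

\begin{rem}
Restricted ensembles for Kac potentials were introduced by Penrose and Lebowitz \cite{PL71}, who bounded their escape rate from above under Newtonian dynamics. Comets \cite{Com87} studied nucleation for a long-range spin flip dynamics in a fixed macroscopic volume. Schonmann and Shlosman \cite{SS98} treated the planar Ising model in infinite volume, whose Glauber dynamics is monotone and has no conservation law. For conservative dynamics in exponentially large volumes, the closest results are those of Bovier, den Hollander and Spitoni \cite{BHS10} and of Baldassarri et al.\ \cite{BGH+24}. They concern a planar lattice gas as the temperature and the density tend to zero, so that the vapour is nearly ideal and the critical droplet has a bounded number of particles. Here the temperature is fixed, each particle of the vapour interacts with order $n$ others, and the droplet solves a nonlocal equation. We know of no earlier two-sided estimate of the nucleation rate for a conservative dynamics at fixed temperature that is uniform in the volume. Barriers of the Cahn--Hilliard energy on large tori are studied in \cite{GW15}. The exponent $3-d/2$ and the role of dimension six were predicted in the physics literature \cite{CH59,KU83,MV04}.
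\end{rem}

\begin{rem}
The proofs use neither dynamical large deviations nor the heteroclinic orbits discussed in \cite{GS20}. We borrow Nehari's method \cite{SW10}, the path method for Dirichlet forms \cite{HS88}, arguments for stable solutions of Gelfand-type equations \cite{Dup11}, and truncation of Green functions \cite{Sta65}. There are three main new ingredients. The first is the description \eqref{defS} of the metastable set by a local monotone functional whose threshold is exactly $\Delta$. The second is a thinning inequality whose error does not depend on $L$. The third is Proposition \ref{prop:nodeep}, which shows that no state of a large box with mean density at least $\rho$ lies in a deeper valley than the uniform state.
\end{rem}

\begin{rem}
We do not obtain the prefactor of the rate, and we do not treat potentials with a repulsive part. The initial law in Theorem \ref{thm:time} is the restricted Gibbs ensemble, as in \cite{PL71,BGH+24}, and not the product law used in \cite{GS20}.
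\end{rem}

\subsection*{Outline}
In Section \ref{s:drop} we prove Theorem \ref{thm:drop} and estimate the free energy released by removing a droplet. In Section \ref{s:ens} we study the restricted ensemble and bound the rate from above. In Section \ref{s:val} we study the free energy in large boxes and complete the proof of Theorem \ref{thm:rate}. Section \ref{s:time} contains the proof of Theorem \ref{thm:time}. Constants $c,C$ depend only on $d,K,\rho$, and from Section \ref{s:val} on also on $M$. Further dependence is shown by subscripts. Distances in $\R^d$ are taken in the maximum norm, and measures on $\T$ are identified with periodic measures on $\R^d$.

\section{Critical droplets in the whole space}\label{s:drop}
We have $p(0)=p'(0)=0$ and $p''(s)=s/(2(\rho+s)^2)$ for $s\ge0$. So on $[0,\infty)$ the function $p$ is increasing and strictly convex, it is comparable to $s^3$ on bounded intervals, and $2p\le j\le C(1+p)$. The function $j$ is convex, and $\omega(s)=j(s)/s^2$ decreases strictly from $1/\rho$ to $0$. On $\cC$ we have
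\[
\Omega=\cP+\tfrac12(\cJ-\cK).
\]
Since $K\ge0$, $|\cK(v)|\le\|v\|_2^2$ and $h(-s)\ge s^2/(2\rho)$ for $0\le s\le\rho$, a signed $v\ge-\rho$ satisfies
\begin{equation}\label{sign}
\Omega(v)\ge\Omega(v_+)+\tfrac{1-\rho}{2\rho}\|v_-\|_2^2 .
\end{equation}

\begin{lem}\label{lem:ray}
Let $v\in\cC$ and $\rho_1=(1+\rho)/2$.
\begin{enumerate}
\item $p(K*v(x))\le\|K\|_\infty\cP(v\1_{Q_1(x)})$ for all $x$, and $\cK(v)\le\rho_1\cJ(v)+C\|K*v\|_\infty\cP(v)$.
\item The map $t\mapsto\Omega(tv)$ increases up to some $t_v>0$ and then decreases to $-\infty$. The sign of $t_v-1$ is that of $\cJ(v)-\cK(v)$, and $\Omega(t_vv)=\cP(t_vv)$.
\item $\Delta=\inf\{\cP(w):w\in\cC,\ \cK(w)\ge\cJ(w)\}>0$. If $\cP(v)\le\Delta$, then $\cK(v)\le\cJ(v)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The first bound is Jensen's inequality. Choose $s_0>0$ with $s^2\le\rho_1j(s)$ on $[0,s_0]$. Write $v=v'+v''$ with $v''=v\1_{\{v>s_0\}}$. Then $\cK(v)\le\|v'\|_2^2+2\|K*v\|_\infty\int v''$, and $\int v''\le C\cP(v)$.

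(b) The function $t^{-1}\frac d{dt}\Omega(tv)=\int v^2\omega(tv)-\cK(v)=t^{-2}(\cJ-\cK)(tv)$ decreases strictly, from $\|v\|_2^2/\rho-\cK(v)>0$ to $-\cK(v)<0$.

(c) The formula for $\Delta$ follows from (b) and the monotonicity of $p$. If $\cK(v)>\cJ(v)$, then $t_v<1$ and $\Delta\le\cP(t_vv)<\cP(v)$. If $\cK(w)\ge\cJ(w)$, then (a) and $2\cP\le\cJ$ give $\|K*w\|_\infty\ge c$, and hence $\cP(w)\ge c$.
\end{proof}

\begin{lem}\label{lem:comp}
Let $v_k\in\cC$ satisfy $\cP(v_k)\to\Delta$ and $\limsup(\cJ-\cK)(v_k)\le0$. After translation and along a subsequence, $v_k$ converges in $L^1_{\rm loc}$ to some $V\in\cC$ with $\cK(V)\ge\cJ(V)$ and $\cP(V)=\Delta$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:ray}(a), $K*v_k$ is uniformly bounded and
\[
(1-\rho_1)\cJ(v_k)\le C\|K*v_k\|_\infty\cP(v_k)+o(1).
\]
So $\cJ(v_k)$ is bounded, and after translation $K*v_k(0)\ge c$. As $p$ is superlinear, a subsequence converges weakly in $L^1_{\rm loc}$ to some $V\ne0$. By convexity, $V\in\cC$ and $\cP(V)\le\Delta$.

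Let $r\ge1$. Since $\cP(v_k\1_{Q_1})\ge c$, we have $\cP(v_k\1_{Q_r^c})\le\Delta$ for large $k$. Hence $\cK\le\cJ$ at $v_k\1_{Q_r^c}$, and subtraction gives
\[
\cJ(v_k\1_{Q_r})\le\cK(v_k)-\cK(v_k\1_{Q_r^c})+o(1)\le\cK(v_k\1_{Q_{r+1}})+o(1).
\]
The right side converges as $k\to\infty$, and the left side is weakly lower semicontinuous. Letting then $r\to\infty$, we find $\cJ(V)\le\cK(V)$. So $\cP(V)=\Delta=\lim\cP(v_k)$. By lower semicontinuity again, the integral of the nonnegative function $\frac12p(v_k)+\frac12p(V)-p(\frac{v_k+V}2)$ tends to zero. Strict convexity gives local convergence in measure, and uniform integrability gives convergence in $L^1_{\rm loc}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:drop}]
(a) Lemma \ref{lem:comp} gives a minimiser $V$. For any minimiser, $t_V=1$, so $\cJ(V)=\cK(V)$ and $\Omega(V)=\Delta$. The function $s\mapsto h(\sqrt s)$ has derivative $\frac12\omega(\sqrt s)$ and is therefore concave. This gives $h(s')\le p(s)+\frac12\omega(s)s'^2$ for $s,s'\ge0$. Hence, for $w\in\cC$,
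\[
\Delta\le\Omega(t_ww)\le\Delta+\tfrac12t_w^2\Big(\int\omega(V)w^2-\cK(w)\Big).
\]
The quadratic form in brackets is thus nonnegative. This remains true for signed $w$, because $\cK(w)\le\cK(|w|)$. The form vanishes at $V$, so $\omega(V)V=K*V$, which is the stated equation. By Lemma \ref{lem:ray}(a), the continuous function $K*V$ vanishes at infinity. Since $K>0$ near $0$, the equation implies $V>0$ everywhere. If $K$ is radially nonincreasing, symmetric decreasing rearrangement preserves $\cJ$ and $\cP$ and does not decrease $\cK$, by the Riesz inequality \cite[Theorem 3.7]{LL01}.

(b) The ray through $V$ gives one inequality. If $\cP(v)\le\Delta$, then $\Omega(v)\ge\cP(v)\ge0$ by \eqref{sign} and Lemma \ref{lem:ray}(c). The functional $\cP$ is continuous on $L^2$. So every admissible path meets $\{\cP=\Delta\}$, where $\Omega\ge\Delta$.

(c) Put $\gamma=1-\rho$. The constants in this part are uniform in $\rho\in[\frac12,1)$. A fixed test function gives $\Delta\le C$. Next take $v=\gamma\phi(\sqrt\gamma\,\cdot)$ with $0\le\phi\in C_c^\infty$. We have $\|v\|_2^2-\cK(v)\le C\|\nabla v\|_2^2$, and $h(s)\le s^2/(2\rho)-cs^3$ on $[0,1]$. So $\Omega(tv)\le\gamma^{3-d/2}(Ct^2-ct^3)$ as long as $tv\le1$. For small $\gamma$, Lemma \ref{lem:ray}(b) gives $\Delta\le C\gamma^{3-d/2}$.

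For the lower bound, let $V$ be a minimiser and $f=K*V=\log(1+V/\rho)$. If $\|f\|_\infty\ge1$, then $\Delta\ge c$ by Lemma \ref{lem:ray}(a). Otherwise $f\asymp V$ and $\Delta\asymp\|f\|_3^3$. The identity $\cK(V)=\cJ(V)$ then gives
\[
\gamma\|V\|_2^2+\big(\|V\|_2^2-\cK(V)\big)\le C\Delta .
\]
Now $|k|^2|\hat K(k)|^2\le C\min(|k|^2,1)\le C(1-\hat K(k))$. Hence $\|\nabla f\|_2^2\le C\Delta$ and $\|f\|_2^2\le C\Delta/\gamma$. For $d\le6$, the Gagliardo--Nirenberg inequality $\|f\|_3^3\le C\|\nabla f\|_2^{d/2}\|f\|_2^{3-d/2}$ yields $\Delta\ge c\gamma^{3-d/2}$. For $d>6$, the exponent $q=2d/(d-2)$ lies in $(2,3)$. Then Sobolev's inequality gives $\Delta\le C\|f\|_q^q\le C\Delta^{q/2}$, so $\Delta\ge c$.
\end{proof}

For large $r$ the truncation $v=V\1_{Q_r}$ has $t_v\le2$, and therefore $\max_t\Omega(tv)\le\Delta+2(\cK(V)-\cK(v))$. Thus, for each $\eps>0$,
\begin{equation}\label{trial}
\text{there is a bounded, compactly supported }v\in\cC\text{ with }\max_t\Omega(tv)<\Delta+\eps .
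\end{equation}

We now turn to profiles that need not decay. Call $v\ge0$ \emph{$R$-subcritical} if $\cP(v\1_{Q_R(x)})\le\Delta$ for all $x\in\Z^d$. Write $v_r=v\1_{Q_r}$ and
\[
c_r=\langle v_r,K*(v-v_r)\rangle,\qquad \cG(v)=\max_{r\in\Z,\ R\le r\le R^2}\big(\Omega(v_r)-c_r\big).
\]
The quantity $\Omega(v_r)-c_r$ is the free energy released by removing $v_r$.

\begin{lem}\label{lem:gain}
\leavevmode
\begin{enumerate}
\item If $R$ is large and $v$ is $R$-subcritical, then $\cG(v)\ge\cP(v_R)-C/R$.
\item Let $v^k$ be $R_k$-subcritical, with $R_k\to\infty$, $\cP(v^k_{R_k})\to\Delta$ and $\limsup\cG(v^k)\le\Delta$. Then along a subsequence $v^k(y_k+\cdot)\to V$ in $L^1_{\rm loc}$, for a critical droplet $V$ and points $y_k\in Q_{R_k^2}$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $w$ be the restriction of $v$ to a bounded set. Two points at distance at most $1$ lie together in at least $(2R-1)^d$ windows, and almost every point lies in $(2R)^d$ windows. By Lemma \ref{lem:ray}(c),
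\[
(2R-1)^d\cK(w)\le\sum_x\cK(w\1_{Q_R(x)})\le(2R)^d\cJ(w).
\]
So $\cK(w)\le(1+C/R)\cJ(w)$. Lemma \ref{lem:ray}(a) also gives
\begin{equation}\label{crude}
\cK(w)\le\rho_1\cJ(w)+C\cP(w).
\end{equation}
Take a convex combination of the two bounds, with weight a large multiple of $1/R$ on \eqref{crude}. This gives $\cK(w)\le(1-\frac1R)\cJ(w)+\frac CR\cP(w)$, and so
\begin{equation}\label{coer}
\Omega(w)\ge(1-C/R)\,\cP(w)+\cJ(w)/(2R).
\end{equation}
Put $J_r=\cJ(v_r)$. Then $c_r\le\frac12\cK(v_{r+1}-v_{r-1})\le J_{r+1}-J_{r-1}$. We claim that
\begin{equation}\label{goodr}
c_r\le(1+J_r)/(2R)\qquad\text{for some integer }r\in[R,R^2].
\end{equation}
Otherwise $1+J_{r+1}\ge(1+\frac1{2R})(1+J_{r-1})$ throughout this range, so that $1+J_{R^2+1}\ge e^{cR}$. This contradicts $J_{R^2+1}\le CR^{2d}$, which follows from $j\le C(1+p)$. By \eqref{coer} and \eqref{goodr},
\begin{equation}\label{gain}
\cG(v)\ge(1-C/R)\cP(v_r)-1/(2R)\ge\cP(v_R)-C/R .
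\end{equation}

(b) Let $w_k=v^k_{r_k}$ with $r_k$ as in \eqref{goodr}. By \eqref{gain}, $\cP(w_k)\to\Delta$. Hence
\[
(\cJ-\cK)(w_k)\le(1+\cJ(w_k))/R_k+o(1).
\]
Together with \eqref{crude}, this shows first that $\cJ(w_k)$ is bounded, and then that $\limsup(\cJ-\cK)(w_k)\le0$. By Lemma \ref{lem:comp}, translates $w_k(y_k+\cdot)$ converge to a critical droplet along a subsequence. The limit is positive everywhere, so the cubes $Q_{r_k}-y_k$ exhaust $\R^d$. The claim follows.
\end{proof}

\section{The restricted ensemble}\label{s:ens}
If $F_x\le\Delta$ for all $x$, then $\mu(Q_1(y))\le\int_{Q_2(y)}u_\mu\le C$ for every $y$. We fix $M_0$, independent of $R$, such that $\|K*\mu\|_\infty<M_0$ for all these configurations. Put
\[
G_x(\mu)=\cG\big((u_\mu-\rho)_+(x+\cdot)\big).
\]
On $\cS$ we have $G_x\ge F_x-C/R$, by Lemma \ref{lem:gain}(a).

We shall compare different numbers of particles at fixed $n$ and $L$. Let $\mathbf E$ denote expectation for a Poisson process of intensity $n\rho$ on $\T$. Let $\mu$ give mass $1/n$ to each of its $|\mu|$ points, and set
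\[
\Theta(\mu)=e^{\frac n2\cK(\mu-\rho)},\qquad Z_k(f)=\mathbf E\big[\Theta(\mu)f(\mu);\,|\mu|=k\big].
\]
Then $\int f\,d\pi=Z_N(f)/Z_N(1)$. A \emph{weight} is a function $\Psi=\prod_x\chi_x(F_x)$, the product being over the integer points of $\T$, where each $\chi_x$ is nonincreasing, equal to $1$ on $[0,\Delta-1/R]$, and equal to $0$ on $[\Delta,\infty)$. A weight vanishes outside $\cS$ and does not decrease when particles are removed. The indicator $\1_\cS$ is a weight.

\begin{prop}\label{prop:thin}
Let $R$ be large, $L\ge3R^2$ and $n\ge n_0(R)$. For every weight $\Psi$, every $x$ and all $1\le k\le N$,
\begin{equation}\label{thin}
Z_k(\Psi e^{nG_x})\le e^{Cn/R}Z_k(\Psi),\qquad 0<Z_{k-1}(\Psi)\le(1+C_R/n)Z_k(\Psi).
\end{equation}
In particular, for $s\ge0$,
\begin{equation}\label{tail}
Z_k(\Psi\1_{\{F_x\ge s\}})\le e^{-n(s-C/R)}Z_k(\Psi).
\end{equation}
\end{prop}
\begin{proof}
We use the marking and thinning theorems and the Mecke formula for Poisson processes \cite{LP18}.

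\emph{Step 1: removing particles.} Let $\phi\ge0$ be bounded and supported in $Q_{R^2}(x)$, and let $q=1-e^{-\phi}$. Give each point $x_i$ an independent mark $y_i$ with density $\eta(\cdot-x_i)$. Then remove it with probability $q(y_i)$, and call the remaining measure $\mu'$. Tilting by $\exp(\sum_i\phi(y_i)-n\rho\int(e^\phi-1))$ multiplies the intensity of the marked process by $e^{\phi(y)}$, and the removal undoes this. So for every $\Phi\ge0$,
\begin{equation}\label{tilt}
\mathbf E\Big[\Phi(\mu')\exp\Big(\sum_i\phi(y_i)-n\rho\int(e^\phi-1)\Big)\Big]=\mathbf E\,\Phi(\mu).
\end{equation}
If $\mu\in\cS$, at most $m=\lceil CR^{2d}n\rceil$ particles can be removed. Take $\Phi=\Theta\Psi\1_{\{k-m\le|\cdot|\le k\}}$ and restrict the left side of \eqref{tilt} to $\{|\mu|=k,\ \mu\in\cS\}$. We use $\Psi(\mu')\ge\Psi(\mu)$ and apply Jensen's inequality conditionally on $\mu$.

Write $u=u_\mu$. The conditional mean of $\sum_i\phi(y_i)$ is $n\int\phi u$, and that of $\mu-\mu'$ is $\bar\mu=(\eta*q)\mu$. The removals are independent and $K(0)\ge0$, so the conditional mean of $\cK(\mu-\mu')$ is at least $\cK(\bar\mu)$. For Lipschitz $f$,
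\[
\Big|\langle f,\bar\mu\rangle-\int fqu\Big|=\Big|\iint(f(x')-f(y))q(y)\eta(y-x')\,\mu(dx')\,dy\Big|\le CaR^{2d}\operatorname{Lip}(f).
\]
The functions $K*\mu$, $K*\bar\mu$ and $K*(qu)$ have Lipschitz constant at most $C$, and $\|K*\mu-K*u\|_\infty\le Ca$. So we may replace $\mu,\bar\mu$ by $u,qu$ in the energy, with an error $CaR^{2d}=C/R$. We obtain
\begin{equation}\label{Lam}
Z_k(\Psi e^{n\Lambda_\phi})\le e^{Cn/R}\sum_{i=0}^mZ_{k-i}(\Psi),
\end{equation}
where $Z_i=0$ for $i<0$ and
\[
\Lambda_\phi=\int\phi u-\rho\int(e^\phi-1)-\langle u-\rho,K*(qu)\rangle+\tfrac12\cK(qu).
\]
Take $x=0$ to ease notation, and let $v=(u-\rho)_+$. For $\phi=\1_{Q_r}\log(1+v/\rho)$ we have $qu=v_r$, and the first two terms of $\Lambda_\phi$ add up to $\int h(v_r)$. Since $u-\rho\le v$, we get $\Lambda_\phi\ge\Omega(v_r)-c_r$. As $\mu$ ranges over $\cS$, these functions $\phi$ are bounded and Lipschitz on $Q_r$, with constants depending only on $R$. By the Arzel\`a--Ascoli theorem there is a fixed family of $C_R$ functions $\phi$ with $\max_\phi\Lambda_\phi\ge G_x-1/R$ on $\cS$. Summing \eqref{Lam} over this family gives
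\begin{equation}\label{step1}
Z_k(\Psi e^{nG_x})\le C_Re^{Cn/R}\sum_{i=0}^mZ_{k-i}(\Psi).
\end{equation}

\emph{Step 2: adding a particle.} Suppose that $k<N$ and
\begin{equation}\label{hyp}
Z_k(\Psi\1_{\{F_x\ge\Delta-2/R\}})\le Z_k(\Psi)/n\qquad\text{for all }x.
\end{equation}
By the Mecke formula and $K(0)\ge0$,
\[
Z_{k+1}(\Psi)\ge\frac{n\rho}{k+1}\,Z_k\Big(\int_{\T}e^{K*(\mu-\rho)(y)}\,\Psi(\mu+\delta_y/n)\,dy\Big).
\]
Adding a particle at $y$ to $\mu\in\cS$ changes $F_x$ only if $y\in Q_{R+1}(x)$, and then by at most $C_R/n\le1/R$. So it leaves $\Psi$ unchanged, unless $F_x(\mu)\ge\Delta-2/R$ for such an $x$. By Jensen's inequality, $\int e^{K*(\mu-\rho)}\ge L^de^{s-\rho}$, where $s=k/(nL^d)$. Using \eqref{hyp} and $K*\mu\le M_0$, we find
\[
Z_{k+1}(\Psi)\ge\frac{\rho}{s'}\,e^{s-\rho}(1-C_R/n)Z_k(\Psi),\qquad s'=\frac{k+1}{nL^d}\le\rho .
\]
Since $s'e^{-s'}\le\rho e^{-\rho}$ and $s'-s\le1/n$, it follows that $Z_k(\Psi)\le(1+C_R/n)Z_{k+1}(\Psi)$.

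\emph{Step 3: induction.} We have $Z_0(\Psi)>0$, and \eqref{hyp} holds for $k=0$. Suppose that it holds for all indices below $k\le N$. By Step 2, the sum in \eqref{step1} is at most $C_Rn\,Z_k(\Psi)$. This gives \eqref{thin} and \eqref{tail} at $k$, with constants that do not depend on $k$. For large $R$ and $n\ge n_0(R)$, \eqref{tail} implies \eqref{hyp} at $k$.
\end{proof}

\begin{prop}\label{prop:upper}
Under the same assumptions, for $M\ge M_0$ and $t\ge0$,
\[
\lambda_M\le L^de^{-n(\Delta-C/R)},\qquad \bP_\nu(\sigma\le t)\le(1+t)L^de^{-n(\Delta-C/R)} .
\]
\end{prop}
\begin{proof}
Let $\chi$ equal $1$ up to $\Delta-1/R$, equal $0$ beyond $\Delta$, and be affine in between. Then $\psi=\prod_x\chi(F_x)$ is Lipschitz and vanishes outside $\cS$, so it belongs to $H^1_0(\cS)\subset H_0^1(D_M)$. On $\cS$, each $F_x$ depends on at most $C_Rn$ particles, with gradient at most $C_R/n$ in each. Each particle affects at most $C_R$ windows. Therefore
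\[
|\nabla\psi|^2\le C_R\sum_x\1_{\{F_x\ge\Delta-1/R\}}\Psi^x,\qquad \Psi^x=\1_{\{F_x<\Delta\}}\prod_{y\ne x}\chi(F_y)^2 .
\]
Each $\Psi^x$ is a weight, and it equals $\psi^2$ on $\{F_x<\Delta-1/R\}$. So \eqref{tail} gives first $Z_N(\Psi^x)\le2Z_N(\psi^2)$, and then
\[
\cE(\psi)\le L^de^{-n(\Delta-C/R)}\|\psi\|_{L^2(\pi)}^2 .
\]
This is the first claim. Let $P^\cS_t$ be the semigroup killed on leaving $\cS$. By positivity and the spectral theorem,
\[
\pi(\cS)\,\bP_\nu(\sigma>t)\ge\langle\psi,P^\cS_t\psi\rangle_\pi\ge\|\psi\|_{L^2(\pi)}^2-t\cE(\psi).
\]
By \eqref{tail} for the weight $\1_\cS$, the ratio $\|\psi\|_{L^2(\pi)}^2/\pi(\cS)$ lies between $1-L^de^{-n(\Delta-C/R)}$ and $1$. The second claim follows.
\end{proof}

\section{Valleys of the free energy in large boxes}\label{s:val}
Fix $M\ge M_0$ and put $z=\rho e^{-\rho}$. A \emph{box of size $\ell$} is a product $B$ of intervals with integer endpoints and lengths in $[\ell,2\ell]$. A \emph{field} on $B$ is a function $\xi=K*m$, where $m\ge0$ is a measure outside $B$ with $\|K*m\|_\infty\le M+1$. Fields are uniformly Lipschitz, and they vanish in $B$ at distance more than $1$ from $\partial B$. A \emph{density} is a nonnegative function on $B$ of finite entropy, extended by zero. Its energy is
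\[
\cF(u)=\int_B\big(u\log(u/z)-u-\xi u\big)-\tfrac12\cK(u).
\]

\begin{defn}
A \emph{route of height $H>0$} from $u$ is a polygonal path of densities that starts at $u$, stays in $\{\cF<\cF(u)+H\}$, and ends at some $u'$ with $\|K*u'\|_\infty\ge M+1$. It is \emph{conservative} if the total mass is constant along it.
\end{defn}

For positive $w$ we write $\Omega_w(\zeta)=\int\big((w+\zeta)\log(1+\zeta/w)-\zeta\big)-\frac12\cK(\zeta)$. When $\zeta\ge0$, this is nonincreasing in $w$.

\begin{lem}\label{lem:bottom}
Suppose that $u$ has no route, respectively no conservative route, of height $H$. Then $u$ is joined in $\{\cF<\cF(u)+H\}$ by a polygonal path, respectively a conservative one, to a density $w$ with $\cF(w)\le\cF(u)$, $\|K*w\|_\infty<M+1$ and
\begin{equation}\label{EL}
w=z'e^{K*w+\xi}\le C\quad\text{on }B .
\end{equation}
Here $z'=z$ in the first case, and $z'\ge0$ is a constant in the second. If $z'>0$, then
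\begin{equation}\label{expand}
\cF(w+\zeta)-\cF(w)=\Omega_w(\zeta)+\log(z'/z)\int\zeta ,
\end{equation}
and
\begin{equation}\label{stab}
\cK(\zeta)\le\int\zeta^2/w
\end{equation}
for all bounded $\zeta$ on $B$, respectively for those with $\int\zeta=0$.
\end{lem}
We call $w$ a \emph{bottom} of $u$.
\begin{proof}
Let $\mathcal U$ be the set of densities that can be joined to $u$ in this way. On $\mathcal U$ we have $\|K*\cdot\|_\infty<M+1$, so the masses and entropies are bounded. Take a minimising sequence $w_k$ for $\cF$ on $\mathcal U$, with $\cF(w_k)\le\cF(u)$, converging weakly in $L^1$ to $w$. Then $\cF(w)\le\inf_{\mathcal U}\cF$ and $\cK(w_k-w)\to0$. By convexity of the entropy,
\[
\cF((1-t)w+tw')\le(1-t)\cF(w)+t\cF(w')+\tfrac12t(1-t)\cK(w-w').
\]
Taking $w'=w_k$ shows that $w\in\mathcal U$. The same inequality shows that every admissible segment from $w$ stays initially in $\mathcal U$. So $w$ is a local minimum along each such segment.

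Put $\tilde w=z'e^{K*w+\xi}$, where in the conservative case $z'$ is chosen so that $\int\tilde w=\int w$. The case of zero mass is trivial. Otherwise, convexity gives
\[
\cF(w+t(\tilde w-w))\le\cF(w)-t\int\big(w\log(w/\tilde w)-w+\tilde w\big)+O(t^2).
\]
Hence $w=\tilde w$, and $z'\le w\le z'e^{2M+2}$. The mean of $w$ is at most $C$, so $w\le C$. Formula \eqref{expand} is a direct computation, and \eqref{stab} is the second order condition.
\end{proof}

The next lemma says that bottoms are nearly uniform away from the boundary.

\begin{lem}\label{lem:liou}
Let $w_k$ be bottoms in boxes exhausting $\R^d$, with constants $z_k'\to z'>0$. Then $z'\le1/e$, and a subsequence converges locally uniformly to some $w\ge\rho'$, where $\rho'\in(0,1]$ solves $\rho'e^{-\rho'}=z'$. If $z'<1/e$, then $w\equiv\rho'$.
\end{lem}
\begin{proof}
By \eqref{EL} the $w_k$ are uniformly bounded and Lipschitz, and a limit solves $w=z'e^{K*w}$. So $\inf w\ge z'e^{\inf w}$, which gives $z'\le1/e$ and $w\ge\rho'$. The limit satisfies \eqref{stab} for all bounded $\zeta$ of compact support. In the conservative case this follows by testing with $\zeta-\alpha_kw_k$, where $\alpha_k=\int\zeta/\int w_k\to0$, since the correction changes both sides by $O(\alpha_k)$. By density, \eqref{stab} holds on $L^2(\R^d)$.

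Suppose that $\rho'<1$. Put $v=w-\rho'$, so that $K*v=\log(1+v/\rho')$, and let $\chi(x)=e^{-\theta|x|_\infty}$. We have $\chi(y)\ge e^{-\theta}\chi(x)$ whenever $K(x-y)\neq0$. Combining \eqref{stab} with $\cK(\zeta)\le\|\zeta\|_2^2$, we get, for $\alpha\in(0,1)$,
\begin{equation}\label{liou}
e^{-\theta}\int\chi^2v\log(1+v/\rho')\le\cK(\chi v)\le\int\chi^2v^2\Big(\frac{1-\alpha}{\rho'+v}+\alpha\Big).
\end{equation}
We claim that, for small $\alpha>0$,
\[
\frac{1-\alpha}{\rho'+s}+\alpha<\frac{\log(1+s/\rho')}s\qquad\text{for all }s\in[0,\sup v],
\]
where the right side equals $1/\rho'$ at $s=0$. The right side is at least $1/(\rho'+s)$, and strictly larger for $s>0$. So the claim holds on $[0,1-\rho')$ for every $\alpha$, and on the remaining compact interval for small $\alpha$. By compactness it persists when the right side is multiplied by $e^{-\theta}$, for small $\theta>0$. Then \eqref{liou} forces $v=0$.
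\end{proof}

\begin{prop}\label{prop:nodeep}
For every $\eps>0$ there are $\delta>0$ and $\ell_0$ such that, in any box of size $\ell\ge\ell_0$ and for any field, every density with mean at least $\rho-\delta$ has a conservative route of height $\Delta+\eps$.
\end{prop}
\begin{proof}
Otherwise there are counterexamples $u_k$ in boxes $B_k$ of sizes $\ell_k\to\infty$, with means at least $\rho-o(1)$. Let $w_k$ be their bottoms. By \eqref{EL} we may assume that $z_k'\to z'>0$. Suppose that $z'<z$. Lemma \ref{lem:liou} then shows that $w_k\to\rho'<\rho$ uniformly at distance at least $\sqrt{\ell_k}$ from $\partial B_k$. The means converge to $\rho'$, which is impossible. So $z'\ge z$. After centring the boxes and passing to a subsequence, $w_k\to w\ge\rho$ locally uniformly.

Take $v$ from \eqref{trial} for $\eps/2$, and $T$ with $T\|K*v\|_\infty\ge M+1$. Put $\alpha_k=\int v/\int w_k$, which tends to zero. For large $k$, the segment $w_k+t(v-\alpha_kw_k)$, $0\le t\le T$, is conservative and ends above $Tv$. By \eqref{expand}, its energy exceeds $\cF(w_k)$ by
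\[
\Omega_{w_k}\big(t(v-\alpha_kw_k)\big)=\Omega_w(tv)+o(1)\le\Omega(tv)+o(1)<\Delta+\eps ,
\]
uniformly in $t$. Appending it to the path from $u_k$ to $w_k$ gives a conservative route of height $\Delta+\eps$, a contradiction.
\end{proof}

We now return to the particles. Divide $\T$ into cubic cells of side $b$, with $1/b$ an integer. The \emph{histogram} of $\mu$ is the function that is constant on cells and gives each cell the same mass as $\mu$. For a box $B\subset\T$, let $E_B(H)$ be the set of configurations in $D_M$ whose histogram in $B$ has a conservative route of height $H$, for the field of the particles outside $B$. We always take $L$ so large that the boxes considered do not interact with their periodic copies.

\begin{lem}\label{lem:hardy}
Let $B$ have size $\ell$ and let $\eps>0$. If $b\le b_0(\ell,\eps)$ and $n\ge n_0(\ell,\eps,b)$, then every symmetric $f\in H^1_0(D_M)$ satisfies
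\[
\int_{E_B(H)}f^2\,d\pi\le e^{n(H+\eps)}\int\sum_{i:\,x_i\in B}|\nabla_if|^2\,d\pi .
\]
\end{lem}
\begin{proof}
By density we may take $f$ Lipschitz, and we extend it by zero. Condition on the labels of the particles in $B$ and on the positions of all others. We may assume that the latter generate a field and that $B$ contains $k\le C_\ell n$ particles, since otherwise $f=0$. Write $\pi^B$ for the conditional law and $\nabla$ for the gradient on $B^k$.

For a vector $\mathbf m$ of occupation numbers of the cells, let $u_{\mathbf m}$ be its histogram and $A_{\mathbf m}\subset B^k$ its set of configurations. Let $\langle\cdot\rangle_{\mathbf m}$ be the Lebesgue average over $A_{\mathbf m}$. There are at most $n^{C_{\ell,b}}$ such vectors. By Stirling's formula and the Lipschitz continuity of $K$ and $\xi$, for every $g\ge0$,
\begin{equation}\label{cells}
\int_{A_{\mathbf m}}g\,d\pi^B=Z^{-1}\exp\big(-n\cF(u_{\mathbf m})+O_\ell(nb)+o(n)\big)\,\langle g\rangle_{\mathbf m},
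\end{equation}
where $Z$ does not depend on $\mathbf m$. The errors are uniform in the conditioning.

Suppose that $u_{\mathbf m}$ has a conservative route of height $H$. Average this route over cells. This does not increase the entropy, and it changes the other terms of $\cF$, as well as $K*u$, by $O_\ell(b)$. Now round the averaged path to occupation vectors, and join successive ones by carrying particles from cell to cell. This gives a chain $\mathbf m=\mathbf m^0,\dots,\mathbf m^s$ in which each step moves one particle to an adjacent cell, and whose histograms stay within $O_{\ell,b}(1/n)$ of the averaged path. By uniform continuity,
\[
\cF(u_{\mathbf m^i})\le\cF(u_{\mathbf m})+H+O_\ell(b)+o(1).
\]
Moreover $\|K*\mu\|_\infty\ge M$ on $A_{\mathbf m^s}$, so $f=0$ there. After erasing loops, $s\le n^{C_{\ell,b}}$.

Each $A_{\mathbf m}$ is a union of cubes of side $b$ in $\R^{dk}$. By symmetry, the averages of $f$, $f^2$ and $|\nabla f|^2$ are the same on all of them. Consecutive classes in the chain contain two cubes with a common face. The Poincar\'e constant of a rectangular box depends only on its longest side. Applying it to one cube, and to the union of two, we get
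\[
\langle f^2\rangle_{\mathbf m}\le\langle f\rangle_{\mathbf m}^2+C\langle|\nabla f|^2\rangle_{\mathbf m},\qquad
\big(\langle f\rangle_{\mathbf m^i}-\langle f\rangle_{\mathbf m^{i+1}}\big)^2\le C\langle|\nabla f|^2\rangle_{\mathbf m^i}+C\langle|\nabla f|^2\rangle_{\mathbf m^{i+1}} .
\]
Hence $\langle f^2\rangle_{\mathbf m}\le C(s+1)\sum_i\langle|\nabla f|^2\rangle_{\mathbf m^i}$. By \eqref{cells},
\[
\int_{A_{\mathbf m}}f^2\,d\pi^B\le e^{nH+O_\ell(nb)+o(n)}\int|\nabla f|^2\,d\pi^B .
\]
Sum over $\mathbf m$ and integrate over the conditioning.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
The upper bound is Proposition \ref{prop:upper} with $R$ large. For the lower bound it suffices to consider symmetric $f$. Indeed, the square root of the symmetrisation of $f^2$ has the same norm as $f$ and no larger Dirichlet form.

Take $\delta$ and $\ell=\ell_0$ from Proposition \ref{prop:nodeep}, and tile $\T$ by boxes of size $\ell$. In $D_M$ the mean density of each box is at most $C$, while that of the torus is $\rho$. So at least $c_\eps L^d$ boxes have mean density at least $\rho-\delta$, that is,
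\[
\sum_B\1_{E_B(\Delta+\eps)}\ge c_\eps L^d\qquad\text{on }D_M .
\]
Summing Lemma \ref{lem:hardy} over the boxes gives $c_\eps L^d\int f^2\,d\pi\le e^{n(\Delta+2\eps)}\cE(f)$. As $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Application to the nucleation time}\label{s:time}
Theorem \ref{thm:rate} does not yet bound $\tau_M$ under $\nu$. The usual passage from $L^2$ to $L^1$ costs a factor $\log(\pi(D_M)/\pi(\cS))$ in time. Our only a priori bound on this factor is of order $nL^d$, which would cancel the gain from the volume. We avoid the loss by showing that regions which make the Gibbs weight large also produce clusters quickly. We fix $\eps\in(0,\Delta)$ and an $R$ for which Proposition \ref{prop:thin} holds.

\begin{lem}\label{lem:prime}
There is an integer $R'>R+1$ such that, for any field, every density $u$ on $Q_{R'}$ with $\int_{Q_{R+1}}p(u-\rho)\ge\Delta-\eps/4$ has a route of height $\eps$.
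\end{lem}
\begin{proof}
Suppose that there are counterexamples $u$ along a sequence $R'\to\infty$, and let $w$ be their bottoms. By Lemma \ref{lem:liou}, $w\to\rho$ locally uniformly. Put $\zeta=u-w$. For $s\in[0,1]$,
\[
\Omega_w(\zeta_+-s\zeta_-)=\Omega_w(\zeta_+)+\Omega_w(-s\zeta_-)+s\langle\zeta_+,K*\zeta_-\rangle .
\]
By \eqref{stab}, the middle term is convex in $s$, and its derivative vanishes at $0$. So the whole expression is nondecreasing in $s$. Thus $\cF$ does not increase along the segment from $u$ to $w+\zeta_+$.

We have $\zeta_+\ne0$ for large $R'$, by the assumption on $u$. As in Lemma \ref{lem:ray}(b), $t^{-1}\frac d{dt}\Omega_w(t\zeta_+)$ is decreasing. If it were nonpositive at $t=1$, then the ray $w+t\zeta_+$, $t\ge1$, would complete a route. Hence $\cK(\zeta_+)<\int\zeta_+\log(1+\zeta_+/w)$, and
\[
\cF(u)-\cF(w)\ge\Omega_w(\zeta_+)\ge\int\Pi(u,w),\qquad \Pi(u,w)=\Big(\frac{u+w}2\log\frac uw-u+w\Big)\1_{\{u>w\}}\ge0 .
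\]
Now $\Pi(u,\rho)=p(u-\rho)$, and $|\partial_w\Pi|\le C(1+u)$ for $w$ near $\rho$. The mass of $u$ in $Q_{R+1}$ is bounded, since $\|K*u\|_\infty<M+1$. So $\cF(u)-\cF(w)\ge\Delta-\eps/4-o(1)$.

Take $v$ from \eqref{trial} for $\eps/4$. Up to any fixed $t$, the ray $w+tv$ has energy at most $\cF(w)+\Delta+\eps/4+o(1)$, which is less than $\cF(u)+\eps$. This gives a route of height $\eps$, a contradiction.
\end{proof}

Tile $\T$ by a rectangular grid of boxes of size $\ell$. Let $B^*$ be the block of $3^d$ boxes centred at $B$. For a configuration in $D_M$ with histogram $u$, call $B$ \emph{active} if the configuration lies in $E_{B^*}(2\eps)$, and put $e(B)=\Omega((u-\rho)\1_B)$.

\begin{lem}\label{lem:class}
There is $c_1>0$, independent of $\ell$, such that the following holds for large $\ell$ and all small enough $b$. If $B$ is not active, then $e(B)\ge-C\ell^{d-1}$. If in addition $F_x\ge\Delta$ for some $x\in B\cap\Z^d$, then $e(B')\ge c_1\ell^d$ for some box $B'\subset B^*$.
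\end{lem}
\begin{proof}
Let $B'\subset B^*$ be a box of the grid. Give it the field of the particles outside $B^*$ and of the histogram in $B^*\setminus B'$. A conservative route in $B'$ is also one in $B^*$, so $u|_{B'}$ has no conservative route of height $\eps$. Let $w$ be its bottom, with constant $z'$, and put $\zeta=(w-\rho)\1_{B'}$. On densities with $\|K*\cdot\|_\infty\le M+1$, the functionals $\cF$ and $\Omega((\cdot-\rho)\1_{B'})$ differ by a constant up to an error $O(\ell^{d-1})$. Hence $e(B')\ge\Omega(\zeta)-C\ell^{d-1}$.

Choose a coordinate hyperplane that bisects the mass of $\zeta_+$. Apply \eqref{stab} to $\zeta_+$ with its sign reversed on one side of it. This gives
\[
\cK(\zeta_+)\le\int\frac{\zeta_+^2}{\rho+\zeta_+}+C\ell^{d-1}\le\cJ(\zeta_+)+C\ell^{d-1}.
\]
By \eqref{sign} and the boundedness of $\zeta$, we get $\Omega(\zeta)\ge c\int|\zeta|^3-C\ell^{d-1}$. At distance more than $1$ from $\partial B'$, \eqref{EL} reads $z'=(\rho+\zeta)e^{-\rho-K*\zeta}$, so that $|z'-z|\le C(|\zeta|+K*|\zeta|)$. Therefore
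\begin{equation}\label{cost}
e(B')\ge c|z'-z|^3\ell^d-C\ell^{d-1}.
\end{equation}
Taking $B'=B$ proves the first claim.

Now suppose that $F_x\ge\Delta$. Since $\|\eta*\mu-\eta*u\|_\infty\le C_Rb$, Jensen's inequality gives $\int_{Q_{R+1}(x)}p(u-\rho)\ge\Delta-\eps/4$ for small $b$. By Lemma \ref{lem:prime} there is a route of height $\eps$ in $Q_{R'}(x)\subset B^*$. Stop it when $\|K*\cdot\|_\infty$ first reaches $M+1$, so that its mass varies by at most $C_{R'}$. For large $\ell$ we can choose $B'\subset B^*$ at distance more than $1$ from $Q_{R'}(x)$.

We use $B'$ as a reservoir. Suppose that $|z'-z|\le\delta\le z/2$. First move the density in $B'$ to its bottom $w$. Then follow the route in $Q_{R'}(x)$, multiplying $w$ by the factor $1+O(C_{R'}\ell^{-d})$ that keeps the total mass fixed. By \eqref{expand}, this compensation costs at most $C_{R'}(\delta+\ell^{-d})$. For small $\delta$ and large $\ell$, we obtain a conservative route of height $2\eps$ in $B^*$. But $B$ is not active. So $|z'-z|>\delta$, where $\delta$ does not depend on $\ell$, and \eqref{cost} proves the second claim.
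\end{proof}

Let $\sP$ denote the set of active boxes.

\begin{prop}\label{prop:count}
For large $\ell$, small $b$, large $n$ and $(10\ell)^d\le L^d\le e^{n\Delta}$,
\[
\pi(D_M\cap\{\#\sP\le m\})\le2e^{C_\ell nm}\,\pi(\cS)\qquad\text{for all }m\ge0 .
\]
\end{prop}
\begin{proof}
Let $\sC$ be the set of boxes that are not active and have $e(B)\ge c_1\ell^d$. Put $k=\#\sP+\#\sC$. By Lemma \ref{lem:class}, every $x$ with $F_x\ge\Delta$ lies within one box of $\sP\cup\sC$. In particular, configurations with $k=0$ belong to $\cS$. Suppose that $k\ge1$. We shall replace the configuration near $\sP\cup\sC$ by vapour, using no more particles than before.

\emph{The region.} Let $\sU_0$ be the union of the boxes within two steps of $\sP\cup\sC$, and let $A$ be a large constant. If the mean density in $\sU_0$ is at least $\rho$, put $\sU=\sU_0$. Otherwise add boxes in order of decreasing mean density, until the union $\sU$ has volume at least $A|\sU_0|$ or is the whole torus. The added part has mean density at least $\rho$. So in every case $\sU$ has mean density at least $(1-1/A)\rho$, and it consists of $\#\sU\le CAk$ boxes. Since $e(B)\ge-C\ell^d$ for every box, Lemma \ref{lem:class} gives
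\begin{equation}\label{sume}
\sum_{B\subset\sU}e(B)\ge c_1\ell^dk-(C+c_1)\ell^d\,\#\sP-C\ell^{d-1}\,\#\sU .
\end{equation}

\emph{The replacement.} Keep the part $\mu^{\rm out}$ of the configuration outside $\sU$. In each box of $\sU$, leave empty the layer of width $1$ along the boundary. Put $\lfloor(1-1/A)\rho nb^d\rfloor$ particles in each remaining cell, in arbitrary positions. The total number of particles does not increase, and it decreases by at most $Cn\ell^d\,\#\sU$. The new boxes satisfy
\begin{equation}\label{newe}
e(B)\le C\ell^d/A^2+C\ell^{d-1}.
\end{equation}
For small $b$, the mollified density of the new particles is at most $\rho$, and its support is disjoint from that of $\eta*\mu^{\rm out}$. So each new value of $F_x$ equals $F_x(\mu^{\rm out})$. This vanishes if $x$ is at distance more than $R+1$ from $\sU^c$. For all other $x$ it is at most $F_x(\mu)$, which is less than $\Delta$ by the choice of $\sU_0$. The new configuration therefore lies in $\cS$.

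\emph{The weights.} Fix $\mu^{\rm out}$, and fix occupation numbers of the cells in $\sU$, either old or new. All unit cubes then have bounded mass. We use Stirling's formula, and we drop the interactions across the boundaries of the boxes of $\sU$. For $b\le1/\ell$ and large $n$, this shows that the Poisson expectation of $\Theta$ on these occupation numbers, conditionally on $\mu^{\rm out}$, equals
\[
e^{\frac n2\cK((\mu-\rho)\1_{\sU^c})}\exp\Big(-n\sum_{B\subset\sU}e(B)+O(n\ell^{d-1}\,\#\sU)\Big).
\]
There are at most $n^{C_{\ell,b}\#\sU}$ choices of old occupation numbers. Sum over them, compare with the new ones using \eqref{sume} and \eqref{newe}, and integrate over $\mu^{\rm out}$. The set of configurations in $D_M$ with a given triple $(\sP,\sC,\sU)$ then has $Z_N$-measure at most
\[
\exp\Big(n\ell^d\big[(C+c_1)\#\sP-c_1k+C(\ell^{-1}+A^{-2})\,\#\sU\big]\Big)\sum_{0\le i\le Cn\ell^d\#\sU}Z_{N-i}(\1_\cS).
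\]
By the second bound in \eqref{thin}, the last sum is at most $n^{C_{R,\ell}\#\sU}Z_N(\1_\cS)$.

The number of triples with a given $k$ is at most $(3L^d+1)^{CAk}\le e^{C'Akn}$. Recall that $\#\sU\le CAk$. Choose first $A$, then $\ell$, and finally $n$ large. The configurations with a given $k\ge1$ and $\#\sP\le m$ then have measure at most $e^{C_\ell nm-nk}Z_N(\1_\cS)$. Summing over $k$ and adding the case $k=0$ completes the proof.
\end{proof}

\begin{prop}\label{prop:mean}
For large $n$ and $L$ with $L^d\le e^{n\Delta}$, we have $\E_\nu\tau_M\le L^{-d}e^{n(\Delta+4\eps)}$.
\end{prop}
\begin{proof}
Fix $\ell$ and $b$ as above, with $b$ small enough for Lemma \ref{lem:hardy} to apply to the blocks $B^*$. Constants in this proof may depend on $\ell$. Put $\lambda=L^de^{-n(\Delta+\eps)}$. By Theorem \ref{thm:rate} and Lemma \ref{lem:hardy}, every symmetric $f\in H^1_0(D_M)$ satisfies
\begin{equation}\label{twoH}
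\lambda\int f^2\,d\pi\le\cE(f),\qquad \int f^2\,\#\sP\,d\pi\le3^de^{3\eps n}\cE(f).
\end{equation}
Let $P_t$ be the semigroup killed on leaving $D_M$. Put $f_0=\1_\cS/\pi(\cS)$, $T=e^{n(\Delta+2\eps)}$ and $g=\int_0^TP_tf_0\,dt$. Then $g$ is symmetric, $0\le g\le T/\pi(\cS)$, and $\int g\,d\pi=\E_\nu[\tau_M\wedge T]$. For $s>0$,
\[
\cE(g\wedge s)=\cE(g,g\wedge s)=\int(f_0-P_Tf_0)(g\wedge s)\,d\pi\le s .
\]
Suppose that a set $E\subset D_M$ satisfies $\alpha\int_Ef^2\,d\pi\le\cE(f)$ for all symmetric $f\in H_0^1(D_M)$. Taking $f=g\wedge s$ gives $\pi(E\cap\{g\ge s\})\le\min(\pi(E),1/(\alpha s))$. Integrating in $s$, we find
\begin{equation}\label{green}
\int_Eg\,d\pi\le\frac1\alpha\Big(1+\log_+\frac{\alpha T\pi(E)}{\pi(\cS)}\Big).
\end{equation}
For $E=\{\#\sP=0\}$ take $\alpha=\lambda$. By Proposition \ref{prop:count}, the right side of \eqref{green} is at most $Cn/\lambda$. For $E=\{2^{i-1}\le\#\sP<2^i\}$, \eqref{twoH} allows $\alpha=3^{-d}2^{i-1}e^{-3\eps n}$. The logarithm is now at most $Cn2^i$, so the right side is at most $Cne^{3\eps n}$. Only $Cn$ values of $i$ occur. Hence
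\[
\E_\nu[\tau_M\wedge T]\le Cn/\lambda+Cn^2e^{3\eps n}.
\]
Finally, Proposition \ref{prop:count} with $m=L^d$ gives
\[
\bP_\nu(\tau_M>t)\le e^{-\lambda t}\big(\pi(D_M)/\pi(\cS)\big)^{1/2}\le e^{-\lambda t+CnL^d}.
\]
Since $\lambda T=L^de^{\eps n}$, it follows that $\E_\nu(\tau_M-T)_+\le1/\lambda$. The claim follows because $L^{-d}e^{n\Delta}\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
We have $\sigma\le\tau_M$ because $\cS\subset D_M$. Proposition \ref{prop:upper} with $C/R\le\eps/2$ gives the lower bound in (a), and the lower bound on the mean. Proposition \ref{prop:mean} holds with an arbitrarily small parameter in place of $\eps$. With Markov's inequality, it gives both upper bounds.

It remains to prove (b). Define
\[
d_x(\mu)=\inf_{y\in Q_{R^2}(x)}\ \inf_V\ \|u_\mu(y+\cdot)-\rho-V\|_{L^1(Q_{1/\eps})},
\]
where $V$ ranges over critical droplets. We claim that there is $\kappa>0$ such that, for all large $R$,
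\begin{equation}\label{gap}
\mu\in\cS,\quad F_x\ge\Delta-1/R,\quad d_x\ge\eps/2\qquad\Longrightarrow\qquad G_x\ge\Delta+\kappa .
\end{equation}
If not, Lemma \ref{lem:gain}(b) gives counterexamples $\mu^k$ for which translates of $(u_{\mu^k}-\rho)_+$ converge in $L^1_{\rm loc}$ to a critical droplet $V$. Since $V>0$, the sets on which these translates vanish have locally vanishing measure. The negative parts of $u_{\mu^k}-\rho$ are bounded by $\rho$, so they also tend to zero. Thus $d_x(\mu^k)\to0$, a contradiction.

Fix $R$ so large that also $C/R\le\kappa/4$ in \eqref{thin}. The measures on $\R^d$ with $\|K*\mu\|_\infty\le M_0$ form a compact set in the vague topology, on which $F_x$ and $d_x$ are continuous. Its subsets
\[
\Gamma_x=\{F_x\ge\Delta,\ d_x\ge\eps\},\qquad \Gamma'_x=\{F_x\le\Delta-1/R\}\cup\{d_x\le\eps/2\}
\]
are closed and disjoint. By the Stone--Weierstrass theorem there is a smooth function $\varphi_0$ of finitely many statistics $\langle\phi_i,\mu\rangle$, $\phi_i\in C_c^\infty$, with values in $[0,1]$, that equals $1$ on $\Gamma_0$ and vanishes together with its derivatives on $\Gamma'_0$. Let $\varphi_x$ be its translate. On $\cS$ the drift and the local masses are bounded. So the generator of \eqref{sde} applied to $\varphi_x$ is bounded on $\cS$ by $C_{R,\eps}$, uniformly in $n$ and in large $L$, and it vanishes on $\Gamma_x'$.

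By reversibility, the law of $X_s$ on $\{s<\sigma\}$ is at most $\nu$. Dynkin's formula, \eqref{gap} and \eqref{thin} now give
\[
\bP_\nu(\sigma\le t,\ \mu_\sigma\in\Gamma_x)\le\E_\nu\varphi_x(\mu_{t\wedge\sigma})\le C_{R,\eps}(1+t)\,\nu\big((\Gamma'_x)^c\big)\le C_{R,\eps}(1+t)e^{-n(\Delta+3\kappa/4)} .
\]
Take $t=L^{-d}e^{n(\Delta+\kappa/4)}\ge1$ and sum over $x$. The result is at most $C_{R,\eps}e^{-n\kappa/2}$. By Proposition \ref{prop:mean}, $\bP_\nu(\sigma>t)\le e^{-n\kappa/8}$. Outside these two events, a window with $F_x(\mu_\sigma)=\Delta$ has $d_x(\mu_\sigma)<\eps$. This is (b).
\end{proof}

\end{document}
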